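\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathcal L}
\newcommand{\QQ}{\mathcal Q}
\renewcommand{\SS}{\mathcal S}
\newcommand{\uu}{\mathfrak u}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\ov}{\overline}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\step}[1]{\smallskip\noindent$\bullet$ {\it #1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title{On primes in arbitrary residue classes to large smooth moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

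\begin{abstract}
We extend the Bombieri--Vinogradov theorem, with its maximum over the residue classes and its saving of any power of $\log x$, to the $x^\delta$--smooth moduli up to $x^{1/2+\delta}$, for some absolute $\delta>0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $x\ge2$ be a real number and let $q\ge1$ be an integer. Write $\pi(y;q,a)$ for the number of primes $p\le y$ in the class $a\bmod q$, and put
$$
E(x;q):=\max_{y\le x}\ \max_{(a,q)=1}\Bigl|\pi(y;q,a)-\frac{\pi(y)}{\varphi(q)}\Bigr|.
$$
We are concerned with the inequality
\begin{equation}\label{goal}
\sum_{q\in\QQ}E(x;q)\ll_A\frac{x}{(\log x)^A}\qquad\text{for every }A>0,
\end{equation}
for sets $\QQ$ of moduli which go beyond $x^{1/2}$. The position of the maximum matters: the class $a$ may depend on $q$ in any way. The classical result is

\begin{theorema}[\cite{Bo}, \cite{Vi}]
For every $A>0$ there is $B>0$ such that the sum of $E(x;q)$ over $q\le x^{1/2}(\log x)^{-B}$ is $O_A(x(\log x)^{-A})$.
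\end{theorema}

The Generalized Riemann Hypothesis gives $E(x;q)\ll x^{1/2}\log x$, so it also stops short of $x^{1/2}$. The expected truth is the Elliott--Halberstam conjecture.

\begin{conjecture}[\cite{EH}]
For every $\eps>0$, the inequality \eqref{goal} holds for the set of all $q\le x^{1-\eps}$.
\end{conjecture}

\subsection{Earlier results beyond $x^{1/2}$}
The first results past this barrier are due to Bombieri, Fouvry, Friedlander and Iwaniec (see \cite{FI}, \cite{Fo}, \cite{BFI1}, \cite{BFI2}). They concern one fixed integer $a$. Zhang \cite{Zh} treated smooth moduli, with classes subject to the Chinese Remainder Theorem. His work was refined by Polymath \cite{Po} and then by Stadlmann. Let $P^+(q)$ be the largest prime factor of $q$, with $P^+(1)=1$.

\begin{theorema}[{\cite[Theorem 1]{St}}]\label{thB}
For every $\eps>0$ there is $\delta>0$ such that, for every $A>0$,
$$
\sup_{a\in\Z}\ \sum_{\substack{q\le x^{21/40-\eps},\ (q,a)=1\\ q\ \mathrm{squarefree},\ P^+(q)<x^\delta}}
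\Bigl|\pi(x;q,a)-\frac{\pi(x)}{\varphi(q)}\Bigr|\ll_{A,\eps}\frac{x}{(\log x)^A}.
$$
\end{theorema}

Here the supremum is outside the sum. Maynard brought it inside, at the price of a weak error term.

\begin{theorema}[{\cite[Theorem 1.1]{Ma}}]\label{thC}
Let $C$ be a large absolute constant and let $\delta>0$. For $Q_1\le x^{1/10-3\delta}(\log x)^{-C}$ and $Q_2\le x^{2/5+4\delta}(\log x)^C$, we have
$$
\sum_{\substack{Q_1\le q_1\le 2Q_1\\ Q_2\le q_2\le 2Q_2}}\ \max_{(a,q_1q_2)=1}
\Bigl|\pi(x;q_1q_2,a)-\frac{\pi(x)}{\varphi(q_1q_2)}\Bigr|
\ll\delta\,\pi(x)+\frac{x(\log\log x)^2}{(\log x)^2}.
$$
\end{theorema}

For fixed $\delta$, this saves only a constant factor on the trivial bound. Maynard also saves any power of $\log x$ when the classes are partly constrained, or when the primes are replaced by a minorant \cite[Theorems 1.2 and 1.3]{Ma}. He leaves open the full extension of Theorem A to moduli of size $x^{1/2+\delta}$ with suitable factorizations, and he identifies the obstacle \cite[\S\S2 and 5]{Ma}: no completely uniform estimate was available for the convolution of two sequences, both of length about $x^{1/2}$. We prove such an estimate and obtain this extension.

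\subsection{The case of primes}
For $\vartheta\ge0$ and $\delta>0$, let
$$
\QQ(x;\vartheta,\delta):=\bigl\{q\le x^{1/2+\delta}\,;\ q=q'q''\text{ with }q'\le x^\vartheta\text{ and }P^+(q'')\le x^\delta\bigr\}.
$$
This set contains all the divisors of its elements.

\begin{theorem}\label{th1}
For every $0\le\vartheta<1/3$ there is $\delta>0$ such that \eqref{goal} holds for $\QQ=\QQ(x;\vartheta,\delta)$. In particular, there is an absolute $\delta>0$ such that, for every $A>0$,
$$
\sum_{\substack{q\le x^{1/2+\delta}\\ P^+(q)\le x^\delta}}\ \max_{(a,q)=1}
\Bigl|\pi(x;q,a)-\frac{\pi(x)}{\varphi(q)}\Bigr|\ll_A\frac{x}{(\log x)^A}.
$$
\end{theorem}

These moduli form a positive proportion of the integers up to $x^{1/2+\delta}$. To our knowledge, \eqref{goal} was not known for any set with this property. It follows that, for all but $O_A(x^{1/2+\delta}(\log x)^{-A})$ of them, the formula $\pi(x;q,a)\sim\pi(x)/\varphi(q)$ holds in \emph{every} reduced class. For the same question, \cite[Corollary 1.4]{Ma} gives the order of magnitude.

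Our $\delta$ is computable but extremely small. Thus Theorem \ref{th1} improves on Theorems \ref{thB} and \ref{thC} in uniformity and in the error term respectively, and not in the size of the moduli. The implied constant is ineffective, because of the Siegel--Walfisz theorem.

\subsection{The case of a general convolution}
For a finitely supported function $f$ and $(a,q)=1$, put
$$
\Delta(f;q,a):=\sum_{n\equiv a\bmod q}f(n)-\frac1{\varphi(q)}\sum_{(n,q)=1}f(n).
$$
We denote by $f^{(\ell)}$ the restriction of $f$ to the integers coprime with $\ell$, and $n\sim N$ means $N<n\le2N$. The bilinear form of Theorem A (see \cite{Mo} and \cite[Theorem 0]{BFI1}) extends in the same way.

\begin{theorem}\label{th2}
For $0\le\vartheta<\nu\le1/2$ there is $\delta>0$ with the following property. Let $B\ge1$, $M,N\ge x^\nu$ and $MN\le x$. Let $\alpha=(\alpha_m)_{m\sim M}$ and $\beta=(\beta_n)_{n\sim N}$ satisfy $|\alpha_m|\le\tau(m)^B$ and $|\beta_n|\le\tau(n)^B$. Suppose that
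\begin{equation}\label{SW}
|\Delta(\beta^{(\ell)};d,a)|\le C_A\,\tau(\ell)^BN(\log x)^{-A}
\end{equation}
for all $A>0$, $d,\ell\ge1$ and $(a,d)=1$. Then, for every $A>0$,
$$
\sum_{q\in\QQ(x;\vartheta,\delta)}\ \max_{(a,q)=1}|\Delta(\alpha*\beta;q,a)|\ll\frac{x}{(\log x)^A},
$$
where the constant depends only on $\vartheta,\nu,A,B$ and the constants in \eqref{SW}.
\end{theorem}

\subsection{The method}
We write $q=rs$ and use Linnik's dispersion method with $r$ fixed, as in \cite{BFI1} and \cite{Zh}. When the class depends on $s$, the dispersion becomes a sum of quadratic forms, indexed by the classes $w\bmod r$, whose variables are pairs $(n,s)$. This pairing, and the use of two further Cauchy--Schwarz inequalities to remove the coefficients, are due to Maynard \cite{Ma}. His procedure amounts to counting cycles of length four in a graph. For sequences of equal lengths, the degenerate cycles of length four already account for the trivial bound.

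We therefore count longer cycles. (For high traces in a different problem of multiplicative number theory, see \cite{HR}.) The difficulty is that arbitrary classes may satisfy many linear relations modulo $r$. The new point, in Proposition \ref{bal}, is that these relations need not be classified. By positivity, their total weight is at most the number of cycles in a divisibility graph, and the divisor bound controls that number.

For sequences of unequal lengths, we combine cycles of length four with the $q$--analogue of van der Corput's method, due to Heath-Brown \cite{HB} and to Graham and Ringrose \cite{GR}. Weil's bounds are the only input from algebraic geometry.

\section{Tools from analytic number theory}

\subsection{Notations and classical results}
The letter $p$ denotes a prime, $\LL=\log2x$, $e(t)=\exp(2\pi it)$ and $e_q(t)=e(t/q)$. A bar over an integer denotes its inverse with respect to the modulus at hand. A star restricts a sum to primitive characters or to invertible classes. The number $\eps>0$ is arbitrarily small and may change from line to line, and implied constants may depend on it. We use the bound $\tau(n)\ll n^\eps$ freely. For a function $f$ on $\Z/r\Z$, we put
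$$
\hat f(u)=\frac1r\sum_{w\bmod r}f(w)e_r(-uw),\qquad \|\hat f\|_1=\sum_{u\bmod r}|\hat f(u)|.
$$
The operator norm of a matrix $\mathsf A$ is written $\|\mathsf A\|$.

\begin{lemma}\label{classical}
The following statements hold.
\begin{enumerate}
\item (See \cite[Chapter 28]{Da}.) For $A,\delta>0$,
$$
\sum_{1<d\le x^{1/2-\delta}}\frac1{\varphi(d)}\sums_{\chi\bmod d}\ \max_{y\le x}\Bigl|\sum_{n\le y}\Lambda(n)\chi(n)\Bigr|\ll_{A,\delta}x\LL^{-A}.
$$
\item (See \cite[Theorem 7.13]{IK}.) For $D,N\ge1$ and complex $\beta_n$,
$$
\sum_{d\le D}\frac d{\varphi(d)}\sums_{\chi\bmod d}\Bigl|\sum_{n\sim N}\beta_n\chi(n)\Bigr|^2\ll(D^2+N)\sum_{n\sim N}|\beta_n|^2.
$$
\item (See \cite[Corollary 11.12]{IK}.) For $r\ge1$ and $u,v\in\Z$,
$$
\Bigl|\sums_{w\bmod r}e_r(uw+v\ov w)\Bigr|\le\tau(r)(u,v,r)^{1/2}r^{1/2}.
$$
\item (Weil, see \cite[\S4]{Po}.) Let $Z\subset\F_p$ be non-empty and let $R(X)=\sum_{z\in Z}\lambda_z/(X-z)$ with $\lambda_z\in\F_p^\times$. Then $\sum_{y\in\F_p\setminus Z}e_p(R(y))\ll_{|Z|}p^{1/2}$.
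\end{enumerate}
\end{lemma}

\subsection{The contribution of primitive characters}
Put
$$
\uu_q(y):=\frac1{\varphi(q)}\sums_{\chi\bmod q}\chi(y),\qquad
W(f;q):=\max_{(a,q)=1}\Bigl|\sum_nf(n)\uu_q(n\ov a)\Bigr|.
$$
We have $|\uu_q|\le1$, and $\uu_q(y)=0$ when $(y,q)>1$. When $(y,q)=1$, M\"obius inversion gives $\varphi(q)\uu_q(y)=\sum_{d\mid(q,y-1)}\mu(q/d)\varphi(d)$. Hence
\begin{equation}\label{l1}
\sum_{y\bmod q}|\uu_q(y)|\le\tau(q).
\end{equation}
If $f\ll x^\eps$ is supported in $[1,X]$ and $q\le x^{2}$, we deduce the trivial bound
\begin{equation}\label{trivial}
W(f;q)\ll x^\eps(X/q+1).
\end{equation}
Sorting the characters by conductor, and using $\varphi(d\ell)\ge\varphi(d)\varphi(\ell)$, we also get
\begin{equation}\label{conductor}
\max_{(a,q)=1}|\Delta(f;q,a)|\le\sum_{d\ell=q,\ d>1}\frac{W(f^{(\ell)};d)}{\varphi(\ell)}.
\end{equation}
The conductors below $x^{1/2-\delta}$ are within the range of the large sieve. For the others we shall save a power of $x$.

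\begin{theorem}\label{th3}
For $0\le\vartheta<\nu\le1/2$ there is $\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$, $M,N\ge x^\nu$ and $MN\le x$. If $\alpha=(\alpha_m)_{m\sim M}$ and $\beta=(\beta_n)_{n\sim N}$ are bounded by $1$, then
$$
\sum_{\substack{q\in\QQ(x;\vartheta,\delta)\\ q>x^{1/2-\delta}}}W(\alpha*\beta;q)\ll_{\vartheta,\nu,\delta}x^{1-\delta/3}.
$$
\end{theorem}

\section{Analytic preparation}

Throughout this section, $\alpha=(\alpha_m)_{m\sim M}$ and $\beta=(\beta_n)_{n\sim N}$ are complex sequences bounded by $1$, extended by zero.

\subsection{Lemmas on exponential sums}
The first lemma is a form of the method of \cite{HB} and \cite{GR}. We present it through Gowers norms (compare with \cite{FKM}).

\begin{lemma}\label{short}
For $L\ge1$ there is $\eta_0=\eta_0(L)\in(0,1/4)$ with the following property. Let $I\ge2$, and let $d\le I^L$ be squarefree with $P^+(d)\le I^{1/4}$. For each $p\mid d$, let $\Phi_p$ be a function on $\F_p$ bounded by $1$. Call $p$ \emph{active} if $\Phi_p(y)=e_p(R(y))$ for $y\notin Z$, where $R$ and $Z$ are as in Lemma \ref{classical} (iv) and $|Z|\le2$. Suppose that the product of the active primes is at least $I^{1/4}$. Then, for every set $\mathcal I$ of at most $I$ consecutive integers,
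$$
\sum_{i\in\mathcal I}\ \prod_{p\mid d}\Phi_p(i)\ll_LI^{1-\eta_0}.
$$
\end{lemma}

\begin{proof}
Choose a product $P$ of distinct active primes with $I^{1/4}\le P\le I^{1/2}$. Let $b=\lfloor8L\rfloor+1$. We can write $d/P=Y_1\cdots Y_b$ with $1\le Y_j\le I^{1/4}$: start from the prime factors, merge two factors as long as two of them are $\le I^{1/8}$, and complete with factors $1$. Put $\Phi=\prod_{p\mid P}\Phi_p$ and $F_j=\prod_{p\mid Y_j}\Phi_p$.

For $\mathbf h\in\{1,\dots,P\}^b$, shifting $i$ by $\mathbf Y\cdot\mathbf h$ changes the sum by $O_L(I^{3/4})$. So it suffices to bound, for each $i$, the average
$$
U=P^{-b}\sum_{\mathbf h}\Phi(i+\mathbf Y\cdot\mathbf h)\prod_{j=1}^bF_j(i+\mathbf Y\cdot\mathbf h).
$$
The factor $F_j$ does not depend on $h_j$. We apply the Cauchy--Schwarz inequality $b$ times, the $j$-th application doubling $h_j$ and removing $F_j$. With $\mathcal C$ denoting complex conjugation, this gives
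$$
|U|^{2^b}\le P^{-2b}\sum_{\mathbf h^0,\mathbf h^1}\ \prod_{\mathbf u\in\{0,1\}^b}\mathcal C^{|\mathbf u|}\Phi\Bigl(i+\sum_jY_jh_j^{u_j}\Bigr).
$$
Since $(Y_j,P)=1$, the variables $y=i+\mathbf Y\cdot\mathbf h^0$ and $k_j=Y_j(h_j^1-h_j^0)$ are jointly equidistributed modulo $P$. Hence the right-hand side equals
$$
\prod_{p\mid P}\ p^{-b-1}\sum_{\mathbf k\in\F_p^b}\ \sum_{y\in\F_p}\ \prod_{\mathbf u\in\{0,1\}^b}\mathcal C^{|\mathbf u|}\Phi_p(y+\mathbf u\cdot\mathbf k).
$$
Apart from $O_b(p^{b-1})$ values of $\mathbf k$, the points $z-\mathbf u\cdot\mathbf k$, with $z\in Z$ and $\mathbf u\in\{0,1\}^b$, are distinct. The sum over $y$ is then $O_b(p^{1/2})$, by Lemma \ref{classical} (iv). Each factor of the product over $p$ is therefore $O_b(p^{-1/2})$, and $|U|^{2^b}\ll_bP^{-1/4}\le I^{-1/16}$. We may take $\eta_0=2^{-b-4}$.
\end{proof}

The next lemma separates a function of $w$ from a function of $\ov w$.

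\begin{lemma}\label{separate}
Let $f$ and $g$ be functions on $\Z/r\Z$, with $\hat f\ge0$. Then
$$
\Bigl|\frac1r\sums_{w\bmod r}f(w)g(\ov w)\Bigr|
\le\max|g|\sum_{\substack{d\mid r\\ d>r^{1/3}}}\frac1d\sum_{\substack{w\bmod r\\ (r/d)\mid w}}f(w)
+\frac{\tau(r)}{r^{1/3}}\,f(0)\,\|\hat g\|_1.
$$
Moreover $f(0)$ and each inner sum over $w$ are non-negative.
\end{lemma}

\begin{proof}
We have
$$
f(0)=\sum_u\hat f(u),\qquad \frac1d\sum_{(r/d)\mid w}f(w)=\sum_{d\mid u}\hat f(u),
$$
which proves the last claim. Now insert $f(w)=\sum_u\hat f(u)e_r(uw)$. We bound trivially the terms with $(u,r)>r^{1/3}$, which gives the first term. For the other $u$, we also expand $g$ and apply Lemma \ref{classical} (iii).
\end{proof}

\subsection{From characters to congruences}
For $s$ squarefree, let
$$
\kappa_s(y):=\prod_{p\mid s}\Bigl(\one_{p\mid y}-\frac1p\Bigr)=\frac1s\sums_{\xi\bmod s}e_s(\xi y).
$$
This function is unchanged when $y$ is multiplied by a unit modulo $s$, and $|\kappa_s(y)|\le(s,y)/s$. Hence, for $(r,s)=1$ and any integers $b,y$,
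\begin{equation}\label{kappa}
\sum_{\substack{n\sim N\\ n\equiv b\bmod r}}|\kappa_s(n-y)|\le\frac1s\sum_{d\mid s}d\Bigl(\frac N{rd}+1\Bigr)\le\tau(s)\Bigl(\frac N{rs}+1\Bigr).
\end{equation}

\begin{lemma}\label{transfer}
If $s$ is squarefree and $(r,s)=1$, then
$$
W(\alpha*\beta;rs)\le\tau(rs)\max_{(a,rs)=1}\Bigl|\sum_{\substack{(m,s)=1\\ mn\equiv a\bmod r}}\alpha_m\beta_n\,\kappa_s(mn-a)\Bigr|.
$$
The same holds with $(n,s)=1$ in place of $(m,s)=1$.
\end{lemma}

\begin{proof}
Let $q=rs$. The function
$$
\mathfrak k(y)=\one_{r\mid y}\,\kappa_s(y)=\frac1q\sum_{h\bmod q,\ (h,s)=1}e_q(hy)
$$
is the kernel of the projection on the frequencies coprime with $s$. The Fourier transform of a primitive character modulo $q$ is supported on the frequencies coprime with $q$, so this projection fixes it. Thus
$$
\uu_q(y\ov a)=\sums_{b\bmod q}\uu_q(b)\,\mathfrak k(y-ab).
$$
In the definition of $W(\alpha*\beta;q)$ we may impose $(m,s)=1$, or $(n,s)=1$, since the other terms vanish. We then insert the last formula with $y=mn$ and use \eqref{l1}.
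\end{proof}

\subsection{Convolution of two sequences of nearly equal lengths}
The following estimate is the heart of the paper. The factor $r$ is arbitrary, and we do not average over it.

\begin{proposition}\label{bal}
There is an absolute constant $\eta_1\in(0,1/10]$ with the following property. Suppose that
$$
r\le x,\qquad 2\le S\le r^{\eta_1},\qquad S^{-\eta_1}\le\frac M{rS},\ \frac N{rS}\le S^{\eta_1}.
$$
Let $\SS$ be a set of squarefree integers $s\sim S$ with $(s,r)=1$ and $P^+(s)\le S^{1/5}$. Then
$$
\sum_{s\in\SS}W(\alpha*\beta;rs)\ll x^\eps\,\frac{MN}r\,S^{-\eta_1}.
$$
\end{proposition}

\begin{proof}
Let $\eta_0=\eta_0(3)$ be given by Lemma \ref{short}, and put
$$
k=\lceil4/\eta_0\rceil,\quad\eta_1=\frac1{18k},\quad J=\frac Mr,\quad K=\frac Nr,\quad G=S^{4\eta_1}.
$$
Both $J$ and $K$ lie in $[S^{1-\eta_1},S^{1+\eta_1}]$. By \eqref{trivial}, we may suppose that $S$ is large.

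\step{Step 1. The dispersion.}
For each $s$, let $a_s$ be a class realizing the maximum in Lemma \ref{transfer}. For $(m,r)=1$, put
$$
X_s(m)=\one_{(m,s)=1}\sum_{n\equiv a_s\ov m\bmod r}\beta_n\,\kappa_s(n-a_s\ov m).
$$
By the Cauchy--Schwarz inequality, it suffices to prove that, for all $|\gamma_s|\le1$,
\begin{equation}\label{D1}
D:=\sum_{m\sim M,\ (m,r)=1}\Bigl|\sum_{s\in\SS}\gamma_sX_s(m)\Bigr|^2\ll x^\eps MK^2S^{-2\eta_1}.
\end{equation}
We expand the square as a sum over pairs $(s,t)$. There are $O(S^2/G)$ pairs with $\gcd(s,t)>G$. By \eqref{kappa}, they contribute
$$
\ll x^\eps MS^2G^{-1}(1+K/S)^2\ll x^\eps MK^2S^{-2\eta_1}.
$$
Let $D'$ be the contribution of the remaining pairs.

\step{Step 2. A family of matrices.}
In the product $X_s(m)\ov{X_t(m)}$, the variables $n$ and $n'$ satisfy $n\equiv a_s\ov m$ and $n'\equiv a_t\ov m\bmod r$. Putting $w\equiv a_sa_t\ov m\bmod r$, we rewrite these conditions as
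$$
a_tn\equiv a_sn'\equiv w,\qquad m\equiv a_sa_t\ov w\pmod r.
$$
So, for fixed $w$, the class of $n$ depends only on $t$, and the class of $n'$ only on $s$.

Let $\omega(u)=\max(0,3-|u|)$. Then $\omega\ge1$ on $[1,2]$, and the Fourier transform of $\omega$ is non-negative. On the set
$$
\mathcal V_w=\{(n,t)\,;\ t\in\SS,\ |n|<3N,\ a_tn\equiv w\bmod r\},
$$
which has $O(SK)$ elements, define a real symmetric matrix $\mathsf A_w$ by
$$
\mathsf A_w(n,t;n',s)=\sqrt{\omega\Bigl(\frac nN\Bigr)\omega\Bigl(\frac{n'}N\Bigr)}
\sum_{\substack{m\sim M,\ (m,st)=1\\ m\equiv a_sa_t\ov w\bmod r}}\kappa_s(n-a_s\ov m)\,\kappa_t(n'-a_t\ov m)
$$
if $\gcd(s,t)\le G$, and by $0$ otherwise. Then $D'$ is the sum, over the invertible $w$, of the Hermitian form $\mathsf A_w$ evaluated at the vector
$$
z(n,t)=\beta_n\ov{\gamma_t}\,\omega(n/N)^{-1/2},
$$
which is bounded by $1$. By H\"older's inequality,
\begin{equation}\label{holder}
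|D'|\ll SK\sums_{w\bmod r}\|\mathsf A_w\|\le rSK\,\mathcal T^{1/(2k)},\qquad
\mathcal T:=\frac1r\sums_{w\bmod r}\tr\mathsf A_w^{2k}.
\end{equation}

\step{Step 3. Expansion of the trace.}
The trace is a sum over cycles $(n_j,s_j)$, with $j$ taken modulo $2k$. Write $a_j=a_{s_j}$, and expand each function $\kappa$ in additive characters. We obtain
\begin{equation}\label{trace}
\tr\mathsf A_w^{2k}=\sum_{\mathbf s}\frac1{(s_1\cdots s_{2k})^2}\sums_{\boldsymbol\xi,\boldsymbol\zeta}f(w)g(\ov w).
\end{equation}
Here $\mathbf s\in\SS^{2k}$ satisfies $\gcd(s_j,s_{j+1})\le G$, the variable $\xi_j$ runs modulo $s_{j+1}$, and $\zeta_j$ runs modulo $s_{j-1}$. The functions $f=\prod_jf_j$ and $g=\prod_jg_j$ on $\Z/r\Z$ are given by
\begin{align*}
f_j(w)&=\sum_{a_jn\equiv w\bmod r}\omega\Bigl(\frac nN\Bigr)e\Bigl(\frac{n\xi_j}{s_{j+1}}+\frac{n\zeta_j}{s_{j-1}}\Bigr),\\
g_j(u)&=\sum_{\substack{m\sim M,\ (m,s_js_{j+1})=1\\ m\equiv a_ja_{j+1}u\bmod r}}e_{s_{j+1}}(-\xi_ja_{j+1}\ov m)\,e_{s_j}(-\zeta_{j+1}a_j\ov m).
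\end{align*}
We need three facts about them.

First, each Fourier coefficient of $f_j$ has the form $r^{-1}\sum_n\omega(n/N)e(n\theta)$. By Poisson summation it is non-negative. Hence
\begin{equation}\label{positive}
\hat f\ge0.
\end{equation}
This holds for all $\mathbf s\in\SS^{2k}$ and all $\boldsymbol\xi,\boldsymbol\zeta$, invertible or not.

Secondly, write $m=m_0+ri$ in $g_j(u)$, and apply Lemma \ref{short} with $I=J+1$ and $d=[s_j,s_{j+1}]\le4S^2\le I^3$. We have $P^+(d)\le S^{1/5}\le I^{1/4}$. Since $\xi_j$ is invertible, every prime dividing $s_{j+1}$ but not $s_j$ is active. The product of these primes is at least $S/G\ge I^{1/4}$. Thus
\begin{equation}\label{sup}
\max|g_j|\ll JS^{-\eta_0/2}.
\end{equation}

Thirdly, the summand of $g_j$, including the coprimality condition, is a function of $m$ of period $d$ bounded by $1$. By Parseval's formula it is a combination of the $e_d(\ell m)$, whose coefficients have absolute values summing to at most $d^{1/2}\le2S$. For every real $\theta$, summation of the geometric series gives
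$$
\frac1r\sum_{v\bmod r}\Bigl|\sum_{m\sim M}e\bigl(m(\theta-v/r)\bigr)\Bigr|\ll J+\log r.
$$
Hence $\|\hat g_j\|_1\ll x^\eps SJ$, and
\begin{equation}\label{wiener}
\|\hat g\|_1\le\prod_j\|\hat g_j\|_1\ll x^\eps(SJ)^{2k}.
\end{equation}

\step{Step 4. Positivity.}
We sum \eqref{trace} over $w$ and apply Lemma \ref{separate} to each term, using \eqref{positive}, \eqref{sup} and \eqref{wiener}. The resulting bound is a combination of quantities which are non-negative for all $\mathbf s,\boldsymbol\xi,\boldsymbol\zeta$. We may therefore drop the conditions $\gcd(s_j,s_{j+1})\le G$, as well as the invertibility of $\xi_j$ and $\zeta_j$. The complete sums over $\xi_j$ and $\zeta_j$ then detect divisibility:
$$
\mathcal N(w):=\sum_{\mathbf s\in\SS^{2k}}\frac1{(s_1\cdots s_{2k})^2}\sum_{\boldsymbol\xi,\boldsymbol\zeta}f(w)
=\sum_{\mathbf s\in\SS^{2k}}\ \prod_{j=1}^{2k}\ \sum_{\substack{a_jn_j\equiv w\bmod r\\ s_{j-1}\mid n_j,\ s_{j+1}\mid n_j}}\omega\Bigl(\frac{n_j}N\Bigr).
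$$
In the first term of Lemma \ref{separate}, the class $w=0$ has weight $1/d<r^{-1/3}$. We conclude that
\begin{equation}\label{TN}
\mathcal T\ll x^\eps J^{2k}\Bigl(S^{-k\eta_0}\max_{w\not\equiv0\bmod r}\mathcal N(w)+S^{2k}r^{-1/3}\mathcal N(0)\Bigr).
\end{equation}

\step{Step 5. Counting the cycles.}
Once $s_{j-1}$ and $s_j$ are known, $n_j$ lies in a fixed class modulo $rs_{j-1}$, so it has $O(1+K/S)$ possible values. This gives at once
$$
\mathcal N(0)\ll S^{2k}(1+K/S)^{2k}.
$$
If $w\not\equiv0\bmod r$, no $n_j$ vanishes. Since $s_{j+1}$ divides $n_j$, it has only $O(x^\eps)$ possible values once $n_j$ is known. We choose $s_1$ and $s_2$ freely, and then $n_2,s_3,n_3,\dots,s_{2k},n_{2k},n_1$ in this order. This gives
$$
\mathcal N(w)\ll x^\eps S^2(1+K/S)^{2k}.
$$
We insert these bounds in \eqref{TN}. Since $k\eta_0\ge4$ and $r^{1/3}\ge S^{6k}$, we find
$$
\mathcal T\ll x^\eps J^{2k}(1+K/S)^{2k}S^{-2}.
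$$
Now \eqref{holder} gives
$$
D'\ll x^\eps MK^2(1+S/K)S^{-1/k}\ll x^\eps MK^2S^{-17\eta_1},
$$
and \eqref{D1} follows.
\end{proof}

\subsection{Convolution of two sequences of unequal lengths}

\begin{proposition}\label{unbal}
For $0<\sigma<1$ there is $\eta_2=\eta_2(\sigma)\in(0,\sigma/20]$ with the following property. Suppose that $M,N\le x$ and
$$
r=r_0r_1\le N,\quad (r_0,r_1)=1,\quad r_1\ge x^\sigma,\quad x^\sigma\le S\le x,\quad rS^2\le Mx^{\eta_2}.
$$
Let $\SS$ be a set of integers $s\sim S$, coprime with $r$, such that $r_1s$ is squarefree and $P^+(r_1s)\le x^{\sigma/200}$. Then
$$
\sum_{s\in\SS}W(\alpha*\beta;rs)\ll_\sigma x^\eps\,\frac{MN}r\Bigl(\Bigl(\frac rN\Bigr)^{1/2}+x^{-\eta_2}\Bigr).
$$
\end{proposition}

\begin{proof}
Let $\eta_0=\eta_0(300/\sigma)$, and put
$$
\eta_2=\frac{\sigma\eta_0}{800},\quad K=\frac Nr,\quad H=\frac{4rS^2}M,\quad T=x^{\sigma/10},\quad I=x^{\sigma/50}.
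$$
We may suppose that $x$ is large. Then $H\le4x^{\eta_2}\le T$ and $2rS<M$.

\step{Step 1. The dispersion.}
Fix a Schwartz function $\Omega\ge0$, with $\Omega\ge1$ on $[1,2]$, whose Fourier transform $\hat\Omega$ is supported in $[-1,1]$. We use the second form of Lemma \ref{transfer}, with maximizing classes $a_s$. By the Cauchy--Schwarz inequality, it suffices to prove that, for all $|\gamma_s|\le1$, the sum
$$
D:=\sum_{m\in\Z}\Omega\Bigl(\frac mM\Bigr)\Bigl|\sum_{s\in\SS}\gamma_s
\sum_{\substack{(n,rs)=1\\ m\equiv a_s\ov n\bmod r}}\beta_n\,\kappa_s(m-a_s\ov n)\Bigr|^2
$$
satisfies
\begin{equation}\label{D2}
D\ll x^\eps MK^2\bigl(K^{-1}+x^{-2\eta_2}\bigr).
\end{equation}
We expand the square, with variables $(s,n)$ and $(t,n')$. The sum over $m$ vanishes unless $a_tn\equiv a_sn'\bmod r$. In that case put $d=[s,t]$. By Poisson summation and the Chinese Remainder Theorem, the sum over $m$ equals
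\begin{equation}\label{poisson}
\frac M{rd}\sum_{|h|\le rd/M}\hat\Omega\Bigl(\frac{hM}{rd}\Bigr)\,e_r(ha_s\ov{dn})\prod_{p\mid d}\phi_p.
\end{equation}
For $p\mid s$ and $p\nmid t$, the local factor is
\begin{equation}\label{local}
\phi_p=\one_{p\nmid h}\ e_p\bigl(ha_s\,\ov{nrd/p}\bigr).
\end{equation}
For $p\mid t$ and $p\nmid s$, it is the same with $(t,n')$ in place of $(s,n)$. For $p\mid\gcd(s,t)$, it is
$$
\phi_p=\sum_{m\bmod p}\kappa_p(m-a_s\ov n)\,\kappa_p(m-a_t\ov{n'})\,e_p\bigl(hm\,\ov{rd/p}\bigr),
$$
which is bounded by $\sum_{m\bmod p}\kappa_p(m)^2\le1$. We record the coprimality conditions by setting $\phi_p=0$ when $p\mid\gcd(n,s)$ or $p\mid\gcd(n',t)$.

If $s=t$, only $h=0$ occurs in \eqref{poisson}, and the product of the $\phi_p$ is $\kappa_s(n-n')$ or $0$. By \eqref{kappa}, these terms contribute $O(x^\eps MK(1+K/S))$, which is acceptable.

If $s\ne t$, the term $h=0$ vanishes by \eqref{local}. With $g=\gcd(s,t)$, the other terms have $0<|h|\le H/g$, and $M/(rd)\le4g/H$. The sum of $4g/H$ over these pairs $(g,h)$ is $O(H)$. We let $w$ be the common class of $a_tn$ and $a_sn'$ modulo $r$, and we pair $n$ with $t$ and $n'$ with $s$, as in Proposition \ref{bal}. The contribution $D'$ of the terms $s\ne t$ then satisfies
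\begin{equation}\label{D3}
D'\ll H\,SK\max_{g,h}\ \sums_{w\bmod r}\|\mathsf B_w\|,
\end{equation}
where $1\le g,|h|\le H$. Here $\mathsf B_w$ is indexed by the $O(SK)$ pairs $(n,t)$ with $n\sim N$, $t\in\SS$ and $a_tn\equiv w\bmod r$. Its entries are
$$
\mathsf B_w(n,t;n',s)=\theta(s,t)\,e_r(ha_s\ov{dn})\prod_{p\mid d}\phi_p,
$$
where $\theta(s,t)\ll1$ vanishes unless $\gcd(s,t)=g$. We fix $g$ and $h$, and we shall prove that
\begin{equation}\label{T4}
\mathcal T:=\sums_{w\bmod r}\tr\bigl((\mathsf B_w\mathsf B_w^*)^2\bigr)\ll rS^4K^4I^{-\eta_0}.
\end{equation}
This is enough. Indeed $\sum_w^*\|\mathsf B_w\|\le r^{3/4}\mathcal T^{1/4}$ and $I^{\eta_0/4}=x^{4\eta_2}$, so \eqref{D3} gives
$$
D'\ll HrS^2K^2x^{-4\eta_2}\ll H^2MK^2x^{-4\eta_2}\ll MK^2x^{-2\eta_2}.
$$

\step{Step 2. A sum over a lattice.}
For $\mathbf s\in\SS^4$, write $a_j=a_{s_j}$ and
$$
\Gamma=\Gamma(\mathbf s)=\{\mathbf n\in\Z^4\,;\ a_1n_1\equiv a_2n_2\equiv a_3n_3\equiv a_4n_4\bmod r\}.
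$$
This lattice has $O(rK^4)$ points in the box $\mathcal B=(N/2,5N/2]^4$. The trace in \eqref{T4} is the sum of the products
$$
\mathsf B_w(n_1,s_1;n_2,s_2)\,\ov{\mathsf B_w(n_3,s_3;n_2,s_2)}\,
\mathsf B_w(n_3,s_3;n_4,s_4)\,\ov{\mathsf B_w(n_1,s_1;n_4,s_4)}.
$$
Taking out the four factors $\theta$, we get
$$
\mathcal T\ll\sum_{\mathbf s}\Bigl|\sum_{\mathbf n\in\Gamma\cap(N,2N]^4}F(\mathbf n)\Bigr|,
$$
where $\gcd(s_j,s_{j+1})=g$ for all $j$ modulo $4$, and $F(\mathbf n)=0$ if $(n_1,r)>1$. The function $F$ is the product of a function of $\mathbf n\bmod r_0$ and of functions $F_p$ of $\mathbf n\bmod p$, for $p\mid r_1s_1s_2s_3s_4$. All these factors are bounded by $1$. If $p\mid s_2$ and $p\nmid hs_1s_3s_4$, then \eqref{local} gives, for $p\nmid n_1n_3$,
\begin{equation}\label{Fp}
F_p(\mathbf n)=e_p\bigl(\lambda(\ov{s_1n_1}-\ov{s_3n_3})\bigr),\qquad
\lambda=hga_2\,\ov{rs_2/p}\not\equiv0\bmod p.
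\end{equation}
There are $O(S^4/T)$ quadruples with $\gcd(s_2,s_4)>T$. Their contribution to \eqref{T4} is acceptable, and we discard them.

\step{Step 3. Choice of a direction.}
For each $\mathbf s$, we claim that there is $\mathbf v\in\Gamma$ such that
\begin{equation}\label{v}
r_0\mid v_j,\quad|v_j|\le\frac r{2I}\quad(1\le j\le4),\qquad
\gcd(v_1,s_2)\le T,\quad\gcd(v_3,s_2)\le T.
\end{equation}
There are $r_1$ points of $\Gamma\cap[0,r)^4$ with coordinates divisible by $r_0$. They have distinct first coordinates and distinct third coordinates. Cut $[0,r)^4$ into at most $(3I)^4$ cubes of side $\le r/(2I)$. One cube contains at least $r_1(3I)^{-4}$ of the points. Subtracting one of them from each, we get that many vectors satisfying the first two conditions of \eqref{v}. On the other hand, the number of multiples $v$ of $r_0$ with $|v|\le r$ and $\gcd(v,s_2)>T$ is at most
$$
\sum_{\ell\mid s_2,\ \ell>T}\Bigl(\frac{2r_1}\ell+1\Bigr)\ll\frac{x^\eps r_1}T.
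$$
Since $I^4=T^{4/5}$, the claim follows.

Averaging over the shifts by $i\mathbf v$, for $1\le i\le I$, we have
\begin{equation}\label{lines}
\sum_{\mathbf n\in\Gamma\cap(N,2N]^4}F(\mathbf n)=\frac1{\lfloor I\rfloor}
\sum_{\mathbf n\in\Gamma\cap\mathcal B}\ \sum_{i\in\mathcal I(\mathbf n)}F(\mathbf n+i\mathbf v).
\end{equation}
Here $\mathcal I(\mathbf n)$ is the set of $1\le i\le I$ with $\mathbf n+i\mathbf v\in(N,2N]^4$. It consists of consecutive integers, by convexity.

\step{Step 4. Cancellation along the lines.}
Call $(\mathbf s,\mathbf n)$ \emph{good} if $\gcd(s_2,s_1n_1-s_3n_3)\le T$. For such a pair, consider the primes $p\mid s_2$ which do not divide
$$
h\,s_1s_3s_4\,v_1v_3\,(s_1n_1-s_3n_3).
$$
Their product is at least $S/(|h|gT^4)\ge ST^{-6}\ge I^{1/4}$. By \eqref{Fp}, the phase of $F_p(\mathbf n+i\mathbf v)$ is the rational function
$$
\frac{\lambda\,\ov{s_1v_1}}{i+n_1\ov{v_1}}-\frac{\lambda\,\ov{s_3v_3}}{i+n_3\ov{v_3}}.
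$$
The two terms cancel only if $n_1\ov{v_1}\equiv n_3\ov{v_3}$ and $s_1v_1\equiv s_3v_3\bmod p$. This would imply $s_1n_1\equiv s_3n_3\bmod p$, which is excluded. If the two poles are distinct, $p$ is active. If they coincide, the function has one pole with a non-zero residue, and $p$ is active again.

The factor of $F$ attached to $r_0$ does not depend on $i$, by \eqref{v}. The other factors correspond to the squarefree modulus $r_1[s_1,s_2,s_3,s_4]\le x^6=I^{300/\sigma}$, whose prime factors are $\le I^{1/4}$. By Lemma \ref{short}, the inner sum in \eqref{lines} is $O(I^{1-\eta_0})$. So the good pairs contribute $O(rS^4K^4I^{-\eta_0})$ to $\mathcal T$.

It remains to count the pairs which are not good. There are $O(S^2rK^2)$ choices for $(s_1,s_3,n_1,n_3)$. Of these, $O(x^\eps SN)$ satisfy $s_1n_1=s_3n_3$. For each of the others, only $O(x^\eps S/T)$ values of $s_2$ have $\gcd(s_2,s_1n_1-s_3n_3)>T$. There are then $O(SK^2)$ choices for $(s_4,n_2,n_4)$. The total is
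$$
\ll x^\eps\bigl(S^2N+S^3rK^2T^{-1}\bigr)SK^2\ll x^\eps rS^4K^4T^{-1}.
$$
Each such pair contributes $O(1)$ to $\mathcal T$. This proves \eqref{T4}, and hence \eqref{D2}.
\end{proof}

\section{Proof of Theorem \ref{th3}}

\subsection{First reductions}
Put
$$
\eta=\min\Bigl(\frac{\eta_1}3,\ \frac14-\frac\vartheta2\Bigr),\qquad
\sigma_0=\frac{\eta\eta_1}2,\qquad
\sigma=\frac12\min(\nu-\vartheta,\ \sigma_0),
$$
and let $\eta_2=\eta_2(\sigma)$. We suppose that $\delta$ is small enough in terms of these numbers, and that $x$ is large. By symmetry, we may assume $N\le M$. By \eqref{trivial}, we may also assume $MN\ge x^{1-\delta}$.

For each modulus $q$, let $q_1$ be the product of the primes $p\le x^\delta$ which divide $q$ exactly once, and write $q=q_0q_1$. If $q_0>x^{\vartheta+\delta}$, then $q$ has a powerful divisor larger than $x^\delta$. The sum of $1/q$ over such $q\le x$ is $O(x^{-\delta/2}\LL)$. By \eqref{trivial}, these moduli contribute $O(x^{1-\delta/2+\eps})$. So we may assume that
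$$
q_0\le x^{\vartheta+\delta}.
$$
For each remaining $q$, we shall choose one factorization $q=rs$ with $s\mid q_1$. We then group the moduli according to $r$ and to the power $S$ of $2$ such that $s\sim S$.

\subsection{The case $N\ge x^{1/2-\sigma_0}$}
Since $q_1\ge x^{1/2-\vartheta-2\delta}>x^\eta$, we can choose $s\mid q_1$ with $x^\eta<s\le x^{\eta+\delta}$. Then $r\ge x^{2/5}$, so $S\le r^{\eta_1}$. We also have $P^+(s)\le x^\delta\le S^{1/5}$. The ratios $M/(rS)$ and $N/(rS)$ lie between $x^{-\sigma_0-\delta}$ and $2x^{\sigma_0+\delta}$, while $S^{\eta_1}\gg x^{2\sigma_0}$. Thus Proposition \ref{bal} applies to each group. Summing over $r$ and $S$, we obtain $O(x^{1-2\sigma_0+\eps})$.

\subsection{The case $N<x^{1/2-\sigma_0}$}
We have $q_0\le Nx^{-\eta_2/2}<q$. Multiplying $q_0$ by the primes of $q_1$ one at a time, we find $r_1\mid q_1$ such that $r=q_0r_1$ satisfies
$$
Nx^{-\eta_2/2-\delta}<r\le Nx^{-\eta_2/2}.
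$$
The factors $r_0=q_0$ and $r_1$ are determined by $r$, because $r_1$ is the product of the primes $p\le x^\delta$ dividing $r$ exactly once. We check that
$$
r_1\ge x^{\nu-\vartheta-\eta_2/2-2\delta}\ge x^\sigma,\qquad S\ge\tfrac12x^{\sigma_0-\delta}\ge x^\sigma,
$$
and
$$
rS^2\le\frac{q^2}r\le\frac{x^{1+3\delta+\eta_2/2}}N\le Mx^{4\delta+\eta_2/2}\le Mx^{\eta_2}.
$$
Moreover $r_1s=q_1$ is squarefree, and $P^+(q_1)\le x^\delta\le x^{\sigma/200}$. Thus Proposition \ref{unbal} applies to each group. Summing over $r$ and $S$, we obtain $O(x^{1-\eta_2/4+\eps})$.

In both cases the bound is $O(x^{1-\delta/3})$, and Theorem \ref{th3} is proved. \qed

\section{Proof of Theorem \ref{th1}}

Fix $\nu$ with $\vartheta<\nu<1/3$, and let $\delta=\min(\delta_0,1/100)$, where $\delta_0$ is given by Theorem \ref{th3}. Write $\QQ=\QQ(x;\vartheta,\delta)$, and let $f_y$ denote the restriction of a function $f$ to $[1,y]$.

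A reduced class modulo $q$ has at most $2\tau(q)$ square roots. So it contains $O(x^\eps(x^{1/2}/q+x^{1/3}))$ prime powers $p^j\le x$ with $j\ge2$, which is negligible after summation over $q\in\QQ$. By partial summation, it is enough to bound the sum over $q\in\QQ$ of $\max_y\max_a|\Delta(\Lambda_y;q,a)|$. We apply \eqref{conductor}, noting that $W(\Lambda_y^{(\ell)};d)=W(\Lambda_y;d)+O(\LL^2)$. It remains to show that
$$
\sum_{d\in\QQ,\ d>1}\ \max_{y\le x}W(\Lambda_y;d)\ll_Ax\LL^{-A}.
$$
Lemma \ref{classical} (i) deals with $d\le x^{1/2-\delta}$. For the larger $d$, we use Vaughan's identity with $V=x^\nu$. Writing $f_\le$ and $f_>$ for the restrictions of $f$ to $n\le V$ and to $n>V$, it reads
$$
\Lambda=\bigl(\Lambda_\le-c_>*1_\le\bigr)+\bigl(\mu_\le*\log-\,c_\le*1\bigr)+\bigl(\mu_>*(\Lambda_>*1)-c_>*1_>\bigr),
$$
where $c=\mu_\le*\Lambda_\le$ is supported in $[1,V^2]$ and $|c(m)|\le\log m$.

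The first bracket is supported in $[1,V^3]$. By \eqref{trivial}, it contributes $O(x^{3\nu+\eps}+x^{1/2+\delta+\eps})$.

For the second bracket, note that $\uu_d$ has sum zero over a period. By \eqref{l1}, we have $|\sum_{n\le z}\uu_d(bn)|\le\tau(d)$ for all $b$ and $z$. By partial summation, this bracket contributes $O(Vx^{1/2+\delta+\eps})$.

On $[1,x]$, the third bracket is a sum of $O(\LL^2)$ convolutions $\alpha*\beta$, with $m\sim M$, $n\sim N$, $M,N\ge V$, $MN\le x$, and coefficients bounded by $\LL$. For $mn\le4x$ and $1\le y\le x$, Perron's formula gives
$$
\one_{mn\le y}=\frac1{2\pi i}\int_{1/\LL-ix^2}^{1/\LL+ix^2}\Bigl(\frac{\lfloor y\rfloor+1/2}{mn}\Bigr)^z\frac{dz}z+O\Bigl(\frac1x\Bigr).
$$
The error term contributes $O(x^{1/2+\delta+\eps})$ in total. On the path of integration we have $(\lfloor y\rfloor+1/2)^z\ll1$, uniformly in $y$, and $\int|dz|/|z|\ll\LL$. For each $z$, we apply Theorem \ref{th3} to the sequences $\alpha_mm^{-z}/\LL$ and $\beta_nn^{-z}/\LL$. So the third bracket contributes $O(x^{1-\delta/3+\eps})$, and the proof is complete. \qed

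\section{Proof of Theorem \ref{th2}}

Let $\delta=\min(\delta_0,1/100)$. By \eqref{conductor}, the sum to be estimated is at most
$$
\sum_{\ell\le x}\frac1{\varphi(\ell)}\sum_{\substack{d\in\QQ(x;\vartheta,\delta)\\ d>1}}W(\alpha^{(\ell)}*\beta^{(\ell)};d).
$$
The coefficients are $O(x^\eps)$. So, by Theorem \ref{th3}, the terms with $d>x^{1/2-\delta}$ contribute $O(x^{1-\delta/4})$. For the other terms we use
$$
W(\alpha^{(\ell)}*\beta^{(\ell)};d)\le\frac1{\varphi(d)}\sums_{\chi\bmod d}
\Bigl|\sum_m\alpha^{(\ell)}_m\chi(m)\Bigr|\,\Bigl|\sum_n\beta^{(\ell)}_n\chi(n)\Bigr|.
$$
By the Cauchy--Schwarz inequality and Lemma \ref{classical} (ii), the sum of this quantity over $d\sim D$ is
$$
\ll\bigl(Dx^{1/2}+x^{1-\nu/2}+x/D\bigr)\LL^{O_B(1)}.
$$
This is acceptable for $\LL^C\le D\le x^{1/2-\delta}$, if $C$ is large enough in terms of $A$ and $B$. Finally, let $1<d\le\LL^C$. By \eqref{SW}, for every $A'>0$,
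$$
\sum_n\beta_n^{(\ell)}\chi(n)=\sums_{a\bmod d}\chi(a)\Delta(\beta^{(\ell)};d,a)\ll d\,\tau(\ell)^BN\LL^{-A'}.
$$
The sum over $m$ is $O(M\LL^{O_B(1)})$. Taking $A'$ large enough, we obtain Theorem \ref{th2}. \qed

\end{document}
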